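# The Lapid–Mao conjecture for symplectic and odd orthogonal groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lapid–Mao formula for the Whittaker coefficients of generic cusp forms on $\mathrm{Sp}_{2n}$ and split $\mathrm{SO}_{2n+1}$. It holds in every rank, over every number field, and with no hypothesis on the local components. The main tool is Beuzart-Plessis's method of passing to a singular limit of $\gamma$-factors inside a Plancherel integral.

## 1. Introduction

Let $F$ be a number field and $G$ one of the following split groups.

| case | $G$ | $N$ | $\rho$ | $\mathrm{Ad}$ | $\kappa$ |
|---|---|---|---|---|---|
| C | $\mathrm{Sp}_{2n}$ | $2n+1$ | $\mathrm{Sym}^2$ | $\wedge^2$ | $2$ |
| B | $\mathrm{SO}_{2n+1}$ | $2n$ | $\wedge^2$ | $\mathrm{Sym}^2$ | $1$ |

Write $[X]=X(F)\backslash X(\mathbb A)$ and use Tamagawa measures. Let $N_G$ be a maximal unipotent subgroup of $G$ and $\psi_G$ a generic character of $[N_G]$. Put
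$$\mathcal W(\varphi)(g)=\int_{[N_G]}\varphi(ug)\psi_G^{-1}(u)\,du,\qquad \langle\varphi,\varphi^\vee\rangle=\int_{[G]}\varphi\varphi^\vee ,$$
and define $\mathcal W^\vee$ in the same way with $\psi_G$ inverted.

Let $L^2_{\rm cusp,\psi}$ be the orthogonal complement, in the cuspidal spectrum, of the forms with $\mathcal W(\varphi)=0$. By Arthur's multiplicity one theorem it contains every $\psi_G$-generic cuspidal representation. An irreducible $\sigma\subset L^2_{\rm cusp,\psi}$ lifts to $\pi=\pi_1\boxplus\dots\boxplus\pi_k$ on $\mathrm{GL}_N$. Here the $\pi_i$ are distinct and cuspidal, and each $L^S(s,\pi_i,\rho)$ has a pole at $s=1$ [CKPSS, GRS2]. Put $\Delta^S=\prod_{i=1}^n\zeta_F^S(2i)$.

**Theorem 1.** *Let $\sigma\subset L^2_{\rm cusp,\psi}$ be irreducible. For all sufficiently large finite sets of places $S$, and all $\varphi\in\sigma$, $\varphi^\vee\in\bar\sigma$ unramified outside $S$,*
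$$\mathcal W(\varphi)(1)\,\mathcal W^\vee(\varphi^\vee)(1)=\frac{\kappa}{2^k}\,\frac{\Delta^S}{L^S(1,\sigma,\mathrm{Ad})}\int^{\rm st}_{N_G(F_S)}\langle\sigma(u)\varphi,\varphi^\vee\rangle\,\psi_G^{-1}(u)\,du .$$

Here $\int^{\rm st}$ is the regularized integral of [LM1, §2]. Since $\mathrm{vol}[G]=2/\kappa$, this is Conjecture 1.2 of Lapid and Mao [LM1] for these groups. We do not treat $\mathrm{SO}_{2n}$.

**Previous results.** The analogous formula is known in the following cases:

- $\mathrm{GL}_n$ and $\mathrm{SL}_n$ [LM1];
- metaplectic groups, with discrete series at infinity [LM2, LM3, ILM];
- unitary groups (Morimoto [Mo]);
- tempered representations of $\mathrm{GSp}_4$ (Furusawa–Morimoto [FM]).

For our groups in general rank, Jo [Jo] reduces the formula to an unproved local identity. His reduction assumes working hypotheses on the descent and, for $\mathrm{SO}_{2n+1}$, an unpublished unfolding. Mao and Wan [MW] prove the fundamental lemma for a trace formula approach to $\mathrm{SO}_{2n+1}$. They also mention ongoing work extending the metaplectic result to other classical groups by theta correspondence or descent. I know of no previous proof of Theorem 1 in general rank.

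**Method.** Beuzart-Plessis [BP1] expands a local zeta integral by the Whittaker–Plancherel formula and applies the functional equation under the integral. He then takes a limit in which the $\gamma$-factors force the measure onto a small part of the tempered dual.

We apply this to the integrals for $G\times\mathrm{GL}_N$. The limit measure is now a point mass, which we compute by classical invariant theory (§6). This gives the required local identity at all places (§7). We also compute the Whittaker function of the descent (§5). In case C this involves a theta function, which accounts for $\kappa$.

The global scheme of §8 is that of [LM2]. The link between such local identities and formal degrees is due to [ILM].

The formal degree formula is an input. In case C we take it from the preprint [BP3], which uses the endoscopic classification; see [HD] for the weighted fundamental lemma underlying that classification. Case B does not use [BP3].

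The case $n=1$ is in [LM1], so we assume $n\ge2$.

## 2. Set-up and quoted results

Fix a nontrivial character $\psi$ of $F\backslash\mathbb A$. Local measures are built from Chevalley bases and the self-dual measure. All $\gamma$-factors are taken with respect to $\psi$.

### 2.1 Groups and integrals

Let $H=\mathrm{Sp}_{2N}$ in case C and $H=\mathrm{SO}_{2N}$ in case B. It acts on a space with basis $x_1,\dots,x_N,x_{-1},\dots,x_{-N}$, where $(x_i,x_{-i})=1$ for $i>0$. Its Lie algebra is
$$\mathfrak h=\Big\{\begin{pmatrix}a&b\\c&-{}^ta\end{pmatrix}\Big\},$$
with $b,c$ symmetric in case C and skew in case B. Let $P$ be the parabolic subgroup $c=0$, and $U_\infty\subset P$ the maximal unipotent subgroup with $a$ upper triangular. In case C, functions on $H$ mean genuine functions on the metaplectic cover.

**Case C.** The group $G$ acts on $\langle x_{\pm1},\dots,x_{\pm n}\rangle$. Let $V$ be the unipotent radical of the stabilizer of the flag defined by $x_{-N},\dots,x_{-(n+1)}$. Let $Y\subset V$ be the subgroup with coordinates $c_{i,n+1}$, $i\le n$, and $V_0\subset V$ the subgroup on which these coordinates vanish. Put
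$$\Lambda=\textstyle\sum_i a_{i,i+1}+\frac12c_{n+1,n+1}\in\mathfrak h^* .$$

**Case B.** The group $G$ fixes $w_0=x_{n+1}+x_{-(n+1)}$ and all $x_{\pm j}$ with $j\ge n+2$. Define $V$ using $x_{-N},\dots,x_{-(n+2)}$, and put $Y=1$, $V_0=V$ and
$$\Lambda=\textstyle\sum_i a_{i,i+1}+c_{n+1,n+2}.$$

Take $N_G=G\cap U_\infty$ and $U=V_0N_G$. The Lie algebra $\mathfrak u$ consists of the matrices with $a$ strictly upper triangular and:

- in case C, $b$ supported on $i,j\le n$, and $c_{ij}=c_{ji}=0$ for $i\le n$, $j\le n+1$;
- in case B, $b$ supported on $i,j\le n+1$, $b_{i,n+1}=-a_{i,n+1}$, and $c_{ij}=0$ for $i,j\le n+1$.

The form $\Lambda$ is a character of $\mathfrak u$. Write $\psi_\Lambda(e^X)=\psi(\Lambda(X))$.

In case C, let $\omega$ be the oscillator representation of $V\rtimes\widetilde G$ on $\mathcal S(F^n)$ whose restriction to $V$ is induced from $\psi_\Lambda^{-1}|_{V_0}$. Put $\Phi^\sharp(x)=(\omega(x)\Phi)(0,\dots,0,1)$. On the left, this function transforms by $\psi_\Lambda^{-1}$ under $V_0$ and by $\psi(b_{nn}/2)$ under $N_G$. Take $\psi_G=\psi_\Lambda\cdot\psi(b_{nn}/2)$.

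In case B put $\Phi^\sharp(vg)=\psi_\Lambda^{-1}(v)$ and $\psi_G=\psi_\Lambda|_{N_G}$. In both cases, varying $\psi$ gives every generic character up to rational conjugacy.

Let $I(\pi,s)$ be the normalized induction of $\pi|\det|^s$ from $P$. In case C we twist by the inverse of the Weil factor through which the cover of $\mathrm{GL}_n$ acts in $\omega$. Applying a Whittaker functional of $\pi$, we view sections as scalar functions that are left $(U_\infty,\psi_\Lambda)$-equivariant. The symbol $f_s$ denotes a flat $K$-finite section. The standard intertwining operator $M(s)$ is formed with a rational Weyl element preserving the Whittaker character of $\mathrm{GL}_N$.

Let $V^-\subset V$ be the subgroup $a=b=0$. Suppressing $\Phi$ from the notation, put
$$A(f)(g)=\int_{V^-}f(vg)\Phi^\sharp(vg)\,dv,\qquad Z(f,W)=\int_{N_G\backslash G}A(f)(g)W(g)\,dg,$$
where $W$ is a $\psi_G^{-1}$-Whittaker function. For an automorphic form $E$ on $H$ put
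$$D(E)(g)=\int_{[V]}E(vg)\sum_{y\in Y(F)}\Phi^\sharp(yvg)\,dv .$$
These are the integrals of [So, GRS1, GRS2], conjugated by the representative of the open orbit.

### 2.2 Quoted results

**(Q1) Descent** ([GRS2, Chapters 2, 3, 10], [So], [GRS1]). Let $\pi$ be as in §1. The limit $E_f=\lim_{s\to1/2}(s-\frac12)^kE(f_s)$ of the Eisenstein series exists and is square integrable. Its constant term along $P$ is $\lim(s-\frac12)^kM(s)f_s$. Let $\mathcal E$ be the representation generated by the $E_f$. The forms $D(E_f)$ are cuspidal and not all zero.

For a cusp form $\varphi^\vee$ and $\mathrm{Re}\,s\gg0$, the pairing $\langle D(E(f_s)),\varphi^\vee\rangle$ equals the adelic integral $Z(f_s,\mathcal W^\vee(\varphi^\vee))$. For normalized unramified data,
$$Z(f^\circ_s,W^\circ)=\Delta_v^{-1}\frac{L(s+\frac12,\sigma_v\times\pi_v)}{L(2s+1,\pi_v,\rho)},\qquad M(s)f_s^\circ=\frac{L(2s,\pi_v,\rho)}{L(2s+1,\pi_v,\rho)}f^\circ_{-s}.$$

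In (Q2)–(Q5) the field is local, with Weil–Deligne group $W'$.

**(Q2) Parameters** ([CKPSS], [JS], [Ar], [At], and the appendix on lifting in [AHKO]). Let $\mathcal T$ be the set of tempered $N$-dimensional representations of $W'$ that are orthogonal of determinant one (case C) or symplectic (case B). It parametrizes the irreducible $\psi_G$-generic tempered representations $\sigma_\phi$, compatibly with twisted $\gamma$-factors.

Write $\phi=\phi_0\oplus\bigoplus_{j\le r}(\tau_j\oplus\tau_j^\vee)$, with $\phi_0$ discrete and the $\tau_j$ irreducible. For $\lambda\in\mathbb C^r$, let $\phi_\lambda$ be obtained by replacing $\tau_j$ with $\tau_j|\cdot|^{\lambda_j}$. Let $\sigma_\lambda$ and $\pi_\lambda$ be the corresponding induced representations of $G$ and $\mathrm{GL}_N$. Then $\sigma_\phi$ is the generic summand of $\sigma_\lambda$ at $\lambda=0$.

Put $e(\lambda)=\max|\mathrm{Re}\,\lambda_j|$. In Theorem 1, each $\sigma_v$ is the generic summand of some $\sigma_\lambda$ with $e(\lambda)<\frac12$, and $\pi_v=\pi_\lambda$. From now on $e(\lambda)<\frac12$.

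**(Q3) Functional equation.** For irreducible generic $\sigma'$ and $\pi$, with parameters $\phi'$ and $\phi$, and $W$ in the Whittaker model of $\sigma'^\vee$,
$$Z(M(s)f_s,W)=c(s,\sigma',\pi)\,\frac{\gamma(s+\frac12,\phi'\otimes\phi)}{\gamma(2s,\rho\phi)}\,Z(f_s,W).$$
The factor $c$ is a nonzero constant times an exponential in $s$. It depends on $\sigma'$ only through its central character, and it is holomorphic in $\lambda$ for $\pi=\pi_\lambda$. We will not need its value.

This combines the identification of the Rankin–Selberg $\gamma$-factors ([So], [Ka], with the corrections in [CFK]), the formulas for the Siegel local coefficients [Sh, Sz], and [CST].

**(Q4) Whittaker functions** ([LM1, §2], [BP2, §2]). There are Whittaker functionals $\ell,\ell^\vee$ on $\sigma_\lambda,\sigma_\lambda^\vee$, holomorphic in $\lambda$, with
$$\int^{\rm st}\langle\sigma_\lambda(u)x,y\rangle\psi_G^{-1}(u)\,du=\ell(x)\ell^\vee(y).$$

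For diagonal $t$ put $\|t\|=\prod\max(|t_i|,|t_i|^{-1})$. Say that a function has *order $\eta$* if it is $O(\delta^{1/2}(t)\|t\|^{-\eta})$ on $tK$, where $\delta$ is the Borel modulus. Whittaker functions of $\sigma_\lambda^\vee$ and of $\pi_\lambda$ have order $-e(\lambda)-\varepsilon$ for every $\varepsilon>0$. This holds locally uniformly in $\lambda$ and uniformly on bounded sets of vectors.

Note that a product of two functions whose orders have positive sum is integrable on $N_G\backslash G$.

**(Q5) Plancherel formula.** For $\xi\in C_c^\infty(G)$, the functional $\ell\circ\sigma_\lambda(\xi)$ is a smooth vector of $\sigma_\lambda^\vee$. Let $B_{\xi,\phi_\lambda}$ be its Whittaker function with respect to $\ell^\vee$. By [BP1, Proposition 2.14.2],
$$\int_{N_G}\xi(ug)\psi_G(u)\,du=\int_{\mathcal T}B_{\xi,\phi'}(g)\,d\mu(\phi').$$
The map $\phi'\mapsto B_{\xi,\phi'}$ is continuous and rapidly decreasing, with values in functions of order $-\varepsilon$. In the $p$-adic case "rapidly decreasing" means compactly supported. In the archimedean case it refers to the norm of the infinitesimal character.

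Let $\gamma^\flat$ denote the leading Taylor coefficient of $\gamma(z,\cdot)$ at $z=0$. Near $\phi$, in the coordinates $\phi_{ix}$ with $x\in\mathbb R^r$,
$$d\mu=\frac{|\gamma^\flat(\mathrm{Ad}\,\phi_{ix})|}{|W_\phi|\,|S_{\phi_0}|}\,\frac{dx}{(2\pi)^r}.\tag{1}$$
Here $W_\phi$ is the group of signed permutations fixing $(\tau_j)$, and $S_{\phi_0}$ is the centralizer of $\phi_0$ in its dual group. For $p$-adic fields, (1) is [BP3, Theorem 1.1] in case C and follows from [ILM] and [Sh] in case B. For archimedean fields it is Harish-Chandra's formula; see [HII].

**(Q6) Theta series** ([Wa], [Li]). The residual spectrum of $\mathrm{Mp}_2$ is spanned by the elementary theta series that are even at every place. A cuspidal representation whose Fourier coefficients are supported on one square class consists of elementary theta series.

## 3. Root exchange

Let $\mathfrak b_d$ and $\mathfrak c_d$ be the parts of the $b$-block and the $c$-block supported on $i+j=d$. Put $\mathfrak u^+=\mathfrak u\cap\mathfrak p$ and
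$$\mathfrak u_d=\mathfrak u^++\mathfrak b_{<d}+(\mathfrak u\cap\mathfrak c_{>d}),\qquad 1\le d\le 2N+1 .$$
The corresponding groups interpolate between $U_{2N+1}=U_\infty$ and $U_1=U$.

Define a subspace $\mathfrak r_d$, with group $R_d$, as follows.

- Suppose $N+1\le d\le2N$, with $d$ even in case C and odd in case B. Then $\mathfrak r_d$ is spanned by the element $k_d\in\mathfrak b_d$ with entries $b_{d-j,j}=(-1)^j$.
- In case C, $\mathfrak r_N$ is spanned by the element $k^-\in\mathfrak c_{N+1}$ with entries $c_{N+1-j,j}=(-1)^{j-n-1}$.
- Otherwise $\mathfrak r_d=0$.

**Lemma 2.** *The spaces $\mathfrak g_d=\mathfrak u_d+\mathfrak u_{d+1}$ and $\mathfrak i_d=\mathfrak u_d\cap\mathfrak u_{d+1}$ are Lie algebras of unipotent groups, and $[\mathfrak g_d,\mathfrak g_d]\subset\mathfrak i_d$. The form $\Lambda([\cdot,\cdot])$ descends to $\mathfrak g_d/\mathfrak i_d$. The images of $\mathfrak u_d$ and $\mathfrak u_{d+1}$ are isotropic, and the radical is $\mathfrak r_d$.*

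*Proof.* We have
$$[\mathfrak u^+,\mathfrak b_e]\subset\mathfrak b_{<e},\qquad[\mathfrak u^+,\mathfrak u\cap\mathfrak c_e]\subset\mathfrak u^++(\mathfrak u\cap\mathfrak c_{>e}),$$
and $\Lambda$ vanishes on these brackets. For $e\le d<e'$, the bracket of $b\in\mathfrak b_e$ and $c\in\mathfrak u\cap\mathfrak c_{e'}$ is $a=bc$. It is supported on the $(e'-e)$-th superdiagonal.

This bracket lies in $\mathfrak i_d$. That is clear in case C. In case B, a nonzero entry $a_{i,n+1}$ comes from some $b_{ij}c_{j,n+1}$ with $j\ge n+2$. So the companion coordinate $b_{i,n+1}$ belongs to $\mathfrak b_{<d}$.

The roots involved lie in a closed set containing no opposite pair, which gives unipotence. The only nonzero pairing is
$$\Lambda([b,c])=\textstyle\sum b_{ij}c_{j,i+1},\qquad b\in\mathfrak b_d/(\mathfrak b_d\cap\mathfrak u),\quad c\in\mathfrak u\cap\mathfrak c_{d+1}.$$
For $d\le2n$, use the coordinates $b_{d-j,j}$ and $c_{d-j,j+1}$ with $n+1\le j\le d-1$. The pairing is then triangular with diagonal entries $\pm1$.

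For $d>2n$ the two spaces are all of $\mathfrak b_d$ and $\mathfrak c_{d+1}$. An element of either kernel must alternate in sign along its antidiagonal. The boundary equations force $b=0$ if $d\le N$, and $c=0$ if $d\ge N+1$. The symmetry condition on the matrices now leaves exactly $\mathfrak r_d$. ∎

Let $B$ be a unipotent group on which $\psi_\Lambda$ is a character. Globally put $E^B(h)=\int_{[B]}E(bh)\psi_\Lambda^{-1}(b)\,db$. Locally let $\mathcal C(B)$ be the space of smooth, left $(B,\psi_\Lambda)$-equivariant functions on $H$ of uniform moderate growth. In the $p$-adic case we require right invariance under an open subgroup.

For $B=U_dR_d$ and $B'=U_{d+1}R_d$ put
$$\mathcal X_d\Psi(h)=\int_{(B\cap B')\backslash B}\Psi(bh)\psi_\Lambda^{-1}(b)\,db .$$
The following is a form of the root exchange lemma of [GRS2].

**Lemma 3.** *(a) Locally, $\mathcal X_d$ converges and maps $\mathcal C(B')$ to $\mathcal C(B)$. It preserves bounded holomorphic families. At almost all places it preserves the value at $1$ of spherical functions.*

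*(b) Globally, $E^B=\mathcal X_dE^{B'}$. Moreover $E^B=0$ if and only if $E^{B'}=0$.*

*Proof.* For $T\in\mathrm{Lie}\,B$ and $X\in\mathrm{Lie}\,B'$ we have
$$\Psi(e^Te^Xh)=\psi\big(\Lambda(X)+\Lambda([T,X])\big)\Psi(e^Th).$$
The pairing is perfect modulo $\mathrm{Lie}(B\cap B')$, by Lemma 2. Take $T$ in a complement to this subspace.

In the $p$-adic case it follows that $T\mapsto\Psi(e^Th)$ is supported in a ball of radius polynomial in $\|h\|$. For spherical data and $h=1$, it is supported on the integral points. In the archimedean case, differentiating in $X$ shows that it is a Schwartz function, with seminorms polynomial in $\|h\|$. This proves (a).

For (b), Fourier expansion along $B'$ gives
$$E^{B\cap B'}(h)=\sum_{b\in((B\cap B')\backslash B)(F)}E^{B'}(bh).$$
Integrate this over $[B]$ against $\psi_\Lambda^{-1}$. The same argument applies with $B$ and $B'$ interchanged. ∎

In case C, the groups $R_{N+1}$ and $R_N$ are opposite root subgroups of a copy of $\mathrm{SL}_2$. Its torus is the centre of $\mathrm{GL}_N$. By Lemma 2 it normalizes $U_{N+1}$ and fixes $\psi_\Lambda$ on that group. Its inverse image in the cover is $\mathrm{Mp}_2$, because $N$ is odd.

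## 4. The local transform

Let the field be local and $f_s\in I(\pi_\lambda,s)$. In case B put $\mathcal X=\mathcal X_1\cdots\mathcal X_{2N}$.

In case C, the function $\Psi=\mathcal X_{N+1}\cdots\mathcal X_{2N}f_s$ is an integral over $\mathfrak c_{>N+1}$. This space has dimension $n(n+1)$, and $\Lambda$ vanishes on it. So $\Psi$ transforms under the torus of $\mathrm{Mp}_2$ by a unitary character times
$$|a|^{N(s+\frac{N+1}2)-2n(n+1)}=|a|^{Ns+n+1}.\tag{2}$$
Thus $g\mapsto\Psi(gh)$ lies in a principal series of $\mathrm{Mp}_2$. Its Jacquet integral
$$\mathcal J\Psi(h)=\int\Psi(e^{xk^-}h)\psi(-x/2)\,dx$$
continues to an entire family of continuous functionals. Hence $\mathcal J\Psi\in\mathcal C(U_{N+1}R_N)$. Put $\mathcal X=\mathcal X_1\cdots\mathcal X_N\,\mathcal J\,\mathcal X_{N+1}\cdots\mathcal X_{2N}$.

**Proposition 4.** *The following hold locally uniformly in the parameters.*

*(a) For $\mathrm{Re}\,s>e(\lambda)$, the integrals $A(f_s)$ and $M(s)f_s$ converge absolutely. The function $A(f_s)$ has order $\eta$ for every $\eta<\mathrm{Re}\,s+\frac12-e(\lambda)$.*

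*(b) $A(f_s)$ continues holomorphically to all $s$, with moderate growth on $G$, and*
$$A(f_s)(g)=\int_Y(\mathcal Xf_s)(yg)\,\Phi^\sharp(yg)\,dy.\tag{3}$$

*(c) If $e(\lambda)=0$, then $A(f_s)$ has order $\frac14$ for $s$ near $0$.*

*Proof.* (a) Put $e'=e(\lambda)+\varepsilon$. By (Q4), $|f_s|$ is dominated by a sum of spherical vectors of Borel-induced representations of $H$. Their parameters have entries $\mathrm{Re}\,s\pm e'$, all positive. The Gindikin–Karpelevich formula gives convergence of both integrals.

In $A(f_s)(tk)$, move $t$ to the left. The Jacobian, the factor $\delta_P^{1/2}$, the Borel modulus of $\mathrm{GL}_N$ and, in case C, the bound $|\Phi^\sharp(vtk)|\ll|\det t|^{1/2}$ together contribute the following power of $|t_i|$:
$$\text{C:}\ \ -(N-n)+(N+1-i)+\tfrac12,\qquad\text{B:}\ \ -(N-n-1)+(N-i).$$
In both cases the product is $\delta^{1/2}(t)|\det t|^{1/2}$. Hence
$$|A(f_s)(tk)|\ll\delta^{1/2}(t)\,|\det t|^{\mathrm{Re}\,s+1/2}\,\|t\|^{e'},$$
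and the same holds for all right derivatives.

Equivariance under the generic character $\psi_G$ lets us insert a factor $\prod_\alpha(1+|\alpha(t)|)^{-j}$ for any $j$, where $\alpha$ runs over the simple roots. Since $|\det t|\,\|t\|\ll\prod_\alpha(1+|\alpha(t)|)^{C}$ for some $C$, part (a) follows.

(b) In the range of (a), formula (3) is Fubini's theorem. Its right side is entire and of moderate growth by Lemma 3 and the discussion of $\mathcal J$.

(c) On the circle $|s-1|=1-\epsilon$, the function $A(f_s)$ has order $\frac12$. On $|s-1|=2$ it has order $-C$, with $C$ independent of $\epsilon$. Apply the three circles theorem at each point $tk$. On $|s-1|\le1+\epsilon$ we obtain order $(1-\theta)/2-\theta C$, where $\theta\to0$ as $\epsilon\to0$. ∎

## 5. The Whittaker function of the descent

Now $F$ is global. Suppose $d\ge N+1$ and $\mathfrak r_d\ne0$. For $t\in F$, let $\Lambda_t$ be the character of $\mathfrak u'=\mathfrak u_d+\mathfrak r_d$ that equals $\Lambda$ on $\mathfrak u_d$ and $t$ on $k_d$.

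**Lemma 5.** *Suppose that $t\ne0$ and that $\mathcal E$ has a nonzero linear form equivariant under $(U_dR_d)(\mathbb A)$ for $\psi_{\Lambda_t}$. Then we are in case C, $d=N+1$, and $t$ lies in a square class depending only on $\mathcal E$.*

*Proof.* The argument is in the style of [MoW]. Take a form on which the functional is nonzero. At almost every place $v$ it is spherical. Being square integrable, it generates the spherical constituent of $I(\pi_v,\frac12)$.

The parameter of $\pi_v$ is $(\chi_1,\dots,\chi_n,\chi_n^{-1},\dots,\chi_1^{-1})$, with an extra $1$ in the middle in case C. Let $Q$ be the stabilizer of the flag
$$\langle x_1,\dots,x_i,\,x_{-N},\dots,x_{-(N+1-i)}\rangle,\qquad i\le n .$$
Its Levi subgroup is $\mathrm{GL}_2^n$, times $\mathrm{SL}_2$ in case C. Comparing Satake parameters, the spherical constituent occurs in the representation induced from $\bigotimes\chi_i\circ\det$ on $Q$. In case C this datum is tensored with the Weil factor and with an even Weil representation of the last factor.

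Twisted Jacquet functors are exact. By Bruhat theory [BZ, §6], the inducing representation of some conjugate $Q'$ of $Q$ therefore has a functional equivariant under $U_dR_d\cap Q'$. So on $\mathfrak u'\cap\mathfrak q'$, the form $\Lambda_t$ is the pullback of an element $\zeta\in\mathfrak{sl}_2^*$. This element is zero or belongs to the one nilpotent orbit supporting the Weil representation. In case B we set $\zeta=0$.

Identify $\mathfrak h^*$ with $\mathfrak h$ by $\frac12\mathrm{tr}$. We obtain $X\in\mathfrak h(F_v)$ with
$$X|_{\mathfrak u'}=\Lambda_t,\qquad X\in\zeta+\mathrm{nil}(\mathfrak q').$$
The flag of $Q'$, together with its orthogonal complements, has $N$ steps. The second condition therefore has these consequences.

- In case C, $X^{N+1}=0$. The nonzero values of $(X^Nw,w)=\pm(\zeta X^nw,X^nw)$ lie in one square class depending only on $v$.
- In case B, $X^N=0$, and $\mathrm{im}\,X^n$ lies in the Lagrangian $L$ of the flag of $Q'$.

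Now put $\deg x_i=i$ and $\deg x_{-j}=d+1-j$, and use the first condition.

*All cases except case B with $d=N+1$.* Here $\mathfrak u_d$ is the sum of $\mathfrak b_{<d}$, $\mathfrak c_{>d}$ and the strictly upper triangular $a$, and $\Lambda$ restricts to $\sum a_{i,i+1}$. So $X$ raises degrees by at most one. Its part of degree one is
$$X_1x_i=x_{i+1}+\beta_ix_{-(d-i)},\qquad X_1x_{-j}=-x_{-(j-1)},$$
where vectors with indices out of range are zero and $\sum_i(-1)^{d-i}\beta_i=2t$.

The coefficient of $x_{-1}$ in $X^{d-1}x_1$ is thus $\sum(-1)^{d-i-1}\beta_i=-2t\neq0$. This is impossible for $d\ge N+3$. For $d=N+1$ it determines the square class of $t$ at almost all places, and hence globally.

*Case B with $d=N+1$.* Again $X$ raises degrees by at most one. The formulas for $X_1$ on vectors of degree less than $n$ are unchanged. In degree $n$ we have
$$X_1x_n=x_{n+1}+\beta_nw_0,\qquad X_1x_{-(n+2)}=-w_0 ,$$
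and $t=\sum_{i\le n}(-1)^{i+1}\beta_i$. It follows that
$$u:=X_1^nx_1=x_{n+1}+(-1)^{n+1}t\,w_0 .$$

The map $X_1$ is injective in degrees at most $n$. By skew-adjointness and counting dimensions, it maps degree $e$ onto degree $e+1$ for all $e\ge2$. Therefore $\mathrm{gr}\,L$, the space of top-degree terms of $L$, contains $u$ and all vectors of degree greater than $n+1$.

This space is a limit of $L$ under a cocharacter of $H$, so it is a Lagrangian in the same family as $L$. Since $u$ is isotropic and $t\ne0$, we get $u=-x_{-(n+1)}$. Thus
$$\mathrm{gr}\,L=\langle x_{-1},\dots,x_{-(n+1)},x_{n+2},\dots,x_N\rangle .$$
It meets the Lagrangian of $Q$ in a line. As $N$ is even, the two lie in opposite families. This contradicts the conjugacy of $Q'$ and $Q$. ∎

Let $f$ and $\Phi$ be pure tensors and $S$ a sufficiently large set of places. Put $f'_v=M_v(\frac12)f_{v,1/2}$ for $v\in S$, and $f'_v=f^\circ_{-1/2}$ otherwise. Put
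$$m^S=\lim_{s\to1/2}(s-\tfrac12)^k\,\frac{L^S(2s,\pi,\rho)}{L^S(2,\pi,\rho)} .$$

**Proposition 6.** *We have*
$$\mathcal W(D(E_f))(g)=\kappa\,m^S\prod_v\kappa^{-1}A(f'_v)(g_v),$$
*and $\kappa^{-1}A(f'_v)(1)=1$ for $v\notin S$.*

*Proof.* Unfolding the sum over $Y(F)$ gives
$$\mathcal W(D(E))(g)=\int_{Y(\mathbb A)}E^U(yg)\Phi^\sharp(yg)\,dy.\tag{4}$$
By (Q1), $E_f^{U_\infty}=m^S\prod f'_v$. For $d\ge N+1$, Fourier expansion along $R_d$ and Lemma 5 give $E^{U_d}=E^{U_dR_d}$, except in case C with $d=N+1$. So case B follows from Lemma 3, (3) and (4).

In case C put $\Psi_v=\mathcal X_{N+1}\cdots\mathcal X_{2N}f'_v$, so that $E_f^{U_{N+1}R_{N+1}}=m^S\prod\Psi_v$. For the same reasons, it remains to prove
$$E_f^{U_{N+1}R_N}=2\,m^S\prod_v\tfrac12\mathcal J\Psi_v,\tag{5}$$
with $\frac12\mathcal J\Psi_v(1)=1$ at almost all places.

For $E\in\mathcal E$, let $\Theta_E$ be the restriction of $E^{U_{N+1}}$ to $\mathrm{Mp}_2(\mathbb A)$. By (2) at $s=-\frac12$, its constant term has exponent $|a|^{1/2}$. Hence $\Theta_E$ is square integrable. Its part orthogonal to the cusp forms is determined by this constant term, and so is a Casimir eigenfunction. Thus $\Theta_E$ lies in the discrete spectrum.

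Apply Lemma 5 to the Fourier coefficients of the projections of the $\Theta_E$ onto irreducible constituents. With (Q6), it shows that all $\Theta_E$ are elementary theta series attached to a single square class.

The centre of $\mathrm{Mp}_2(F_v)$ is central in the cover of $H(F_v)$ and acts on $\mathcal E$ by a character. So at each place these theta series have a fixed parity. By Lemma 3(b) and $E^{U_\infty}\not\equiv0$, some $\Theta_E$ has a nonzero constant term. The parity is therefore even everywhere.

By (Q1), some $D(E)$ is a nonzero element of $L^2_{\rm cusp,\psi}$. By (4) and Lemma 3, some $\Theta_E$ then has a nonzero coefficient along $R_N$ for the character $\psi(x/2)$. This identifies the square class. We conclude that
$$\Theta_E(g)=\sum_{y\in F}(g\cdot\eta)(y),$$
where $\eta\in\mathcal S(\mathbb A)$ is even at every place, in the model in which $e^{xk^-}$ acts by $\psi(xy^2/2)$.

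The $\psi(x/2)$-coefficient of this series along $R_N$ is $2\eta(1)$. By Poisson summation, its constant term along $R_{N+1}$ is $g\mapsto\int_{\mathbb A}g\cdot\eta$. The latter map is an injective tensor product of local maps. The local Jacquet integral is the Fourier transform
$$\int\!\!\int\eta_v(y)\,\psi\big(x(y^2-1)/2\big)\,dy\,dx=\eta_v(1)+\eta_v(-1)=2\eta_v(1).$$
Apply this to all translates of $E_f$. Since $\eta_v=1_{\mathcal O_v}$ for almost all $v$, we obtain (5). ∎

## 6. The spectral limit

The field is local again. Let $\epsilon(\sigma)$ be the value at $-1$ of the central character in case C, and $1$ in case B. The next result plays the role of [BP1, Proposition 3.4.1].

**Proposition 7.** *Fix $\phi\in\mathcal T$. Let $h(z,\phi')$ be continuous on $[0,\frac14]\times\mathcal T$ and rapidly decreasing in $\phi'$, uniformly in $z$. Then*
$$\lim_{z\to0^+}\int_{\mathcal T}h(z,\phi')\,\frac{\gamma(2z,\rho\phi)}{\gamma(z,\phi'\otimes\phi)}\,d\mu(\phi')=\kappa\,\epsilon(\sigma_\phi)\,h(0,\phi).$$

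*Proof.* Write $\phi=\bigoplus m_\tau\tau$ with the $\tau$ distinct and irreducible. Call $\tau$ *good* if it is self-dual of the same sign as $\phi$. Let $p$ be the number of good constituents, and put $\nu=\dim(\rho\phi)^{W'}$. Recall that the $\gamma$-factor of a tempered representation vanishes at $0$ to an order equal to the dimension of its invariants.

*Step 1: a model integral.* Consider multiplicities $m'=(m'_\tau)$ such that $\phi^{m'}=\bigoplus m'_\tau\tau$ is self-dual of the sign of $\phi$ and has dimension at most $N$. Let $C_{m'}$ be the compact form of the connected centralizer of $\phi^{m'}$ in its isometry group. It has a factor $\mathrm{SO}(m'_\tau)$ for each good $\tau$, a factor $\mathrm{Sp}(m'_\tau)$ for each other self-dual $\tau$, and a factor $\mathrm U(m'_\tau)$ for each dual pair.

Put $\Xi=(\phi^{m'}\otimes\phi)^{W'}$. For each factor, $\Xi$ contains $m_\tau$ copies of the standard representation, together with $m_\tau$ copies of its dual in the unitary case. Molien's formula says that
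$$P_{m'}(z):=\int_{C_{m'}}\det(1-e^{-z}g\mid\Xi)^{-1}dg=\sum_j\dim\mathbb C[\Xi]_j^{C_{m'}}\,e^{-jz}.$$

We use the fundamental theorems of invariant theory. The invariant ring is finite over the subring generated by the entries of the Gram matrices. These matrices are symmetric, skew or general of size $m_\tau$, and they have $\nu$ distinct entries in all.

If $m'\ne m$, then some $m'_\tau<m_\tau$. The corresponding Gram matrix is singular, so $P_{m'}(z)=O(z^{1-\nu})$.

If $m'=m$, the entries are algebraically independent. Each orthogonal factor adds a determinant, whose square is the Gram determinant. Hence
$$P_m(z)=(1-e^{-2z})^{-\nu}\prod_{\tau\ \rm good}(1+e^{-m_\tau z})\sim2^p(2z)^{-\nu}.$$

Let $X$ run over a Cartan subalgebra of $C_{m'}$, with the usual coordinates $x_1,\dots,x_r$. Its eigenvalues on $\Xi$ are among $0,\pm ix_j$. Define the positive measure
$$\beta_{m',z}=(2z)^\nu\,\frac{\prod_\alpha|\alpha(X)|}{\det(z+X\mid\Xi)}\,\frac{dx}{(2\pi)^r},$$
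where $\alpha$ runs over all roots. By Weyl's integration formula, $(2z)^\nu|W(C_{m'})|P_{m'}(z)$ is the integral over $[-\pi,\pi]^r$ of a positive density. This density is $\ll\beta_{m',z}$ everywhere and $\gg\beta_{m',z}$ near $0$.

For $m'\ne m$, the $\beta_{m',z}$-mass of a small fixed ball therefore tends to $0$.

For $m'=m$, the decomposition $\phi\otimes\phi=\rho\phi\oplus\mathrm{Ad}\,\phi$ gives $\dim\Xi=\nu+\dim C_m$. The substitution $X=zX'$ thus turns $\beta_{m,z}$ into a measure independent of $z$. The rescaled Weyl density converges to it pointwise. Fatou's lemma shows that this measure is finite, and dominated convergence then gives its mass. We conclude that
$$\beta_{m,z}\longrightarrow2^p\,|W(C_m)|\,\delta_0.\tag{6}$$

*Step 2: localization.* Fix a small $\varepsilon_0>0$ such that the twists $\tau|\cdot|^{iy}$, with $\tau\subset\phi$ and $|y|\le2\varepsilon_0$, are pairwise distinct. For $\phi'\in\mathcal T$, let $m'_\tau$ count its constituents of the form $\tau|\cdot|^{iy}$ with $|y|<\varepsilon_0$. This partitions $\mathcal T$ into finitely many sets $\mathcal T_{m'}$. On $\mathcal T_{m'}$ we have
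$$\phi'=\phi^{m'}|\cdot|^X\oplus\phi'',\qquad|x_j|<\varepsilon_0,$$
where $\phi''$ has no such constituent. The coordinates in (1) split into those of $X$ and those of $\phi''$.

The zeros of $\gamma(z,\phi'\otimes\phi)$ within distance $\varepsilon_0$ of $0$ are those of $\det(z+X\mid\Xi)$. Decompose $\mathrm{Ad}\,\phi'$ into weight spaces for the twisting variables. Each root $\alpha$ of $C_{m'}$ then contributes to $\gamma^\flat(\mathrm{Ad}\,\phi')$ a factor vanishing on $\alpha(X)=0$. The remaining factors are polynomially bounded in $\phi''$, by compactness in the $p$-adic case and by [BP1, Lemma 2.12.1] in the archimedean case.

Since $h$ decreases rapidly, we may integrate out $\phi''$. The contribution of $\mathcal T_{m'}$ is dominated by $\beta_{m',z}$ on $|x_j|<\varepsilon_0$. By Step 1, only an arbitrarily small neighbourhood of $\phi$ contributes to the limit.

*Step 3: the constant.* As $(z,X)\to0$ with $X$ generic,
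$$\gamma(z,\phi|\cdot|^X\otimes\phi)\sim\det(z+X\mid\Xi)\,\gamma^\flat(\phi\otimes\phi),\qquad\gamma(2z,\rho\phi)\sim(2z)^\nu\gamma^\flat(\rho\phi),$$
$$|\gamma^\flat(\mathrm{Ad}(\phi|\cdot|^X))|\sim\prod_\alpha|\alpha(X)|\cdot|\gamma^\flat(\mathrm{Ad}\,\phi)| .$$
Also $\gamma^\flat(\phi\otimes\phi)=\gamma^\flat(\rho\phi)\gamma^\flat(\mathrm{Ad}\,\phi)$. By (1) and (6), the limit is
$$\frac{2^p\,|W(C_m)|}{|W_\phi|\,|S_{\phi_0}|}\cdot\frac{|\gamma^\flat(\mathrm{Ad}\,\phi)|}{\gamma^\flat(\mathrm{Ad}\,\phi)}\cdot h(0,\phi).$$

Let $p_0$ and $p_1$ count the good $\tau$ of even and odd multiplicity. Then $|W_\phi|=2^{p_0}|W(C_m)|$ and $|S_{\phi_0}|=2^{p_1}/\kappa$. So the first factor is $\kappa$.

The second factor is $\varepsilon(\frac12,\mathrm{Ad}\,\phi)^{-1}$, because $L(z,\mathrm{Ad}\,\phi)>0$ for $z>0$. By Deligne [De], the root number of an orthogonal representation of determinant one is given by its second Stiefel–Whitney class. In case B this class is trivial, since the dual group is simply connected. In case C we have $w_2(\wedge^2\phi)=(N-2)w_2(\phi)=w_2(\phi)$. The root number is then $\varepsilon(\frac12,\phi)$, which equals $\epsilon(\sigma_\phi)$ by Lapid [La]. ∎

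## 7. The local identity

Let $e(\lambda)<\frac12$ and $f_s\in I(\pi_\lambda,s)$. By Proposition 4(a) and (Q4), the integral $Z(f_{1/2},W)$ converges for $W$ attached to $\sigma_\lambda^\vee$, because $1-2e(\lambda)>0$. It defines a continuous functional on $\sigma_\lambda^\vee$, that is, a distribution vector $z_f$ of $\sigma_\lambda$.

**Theorem 8.** *Over any local field of characteristic zero, for all $\xi\in C_c^\infty(G)$,*
$$\int_GA\big(M(\tfrac12)f_{1/2}\big)(g)\,\xi(g)\,dg=\kappa\,\epsilon(\sigma_\lambda)\,c(\tfrac12,\sigma_\lambda,\pi_\lambda)\,Z(f_{1/2},B_{\xi,\phi_\lambda}).\tag{7}$$

*Proof.* First suppose that $\phi=\phi_\lambda$ is tempered, and put $\pi=\pi_\lambda$. The section $M(s)f_s$ is a finite combination of flat sections of $I(\pi,-s)$, with meromorphic coefficients. By Proposition 4(c), both $A(f_s)$ and $A(M(s)f_s)$ have positive order for small $s\ne0$. We may therefore insert (Q5) and then apply (Q3):
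$$\int_GA(M(s)f_s)\,\xi=\int_{\mathcal T}c(s,\sigma_{\phi'},\pi)\,\frac{\gamma(s+\frac12,\phi'\otimes\phi)}{\gamma(2s,\rho\phi)}\,Z(f_s,B_{\xi,\phi'})\,d\mu(\phi').\tag{8}$$

For $s$ near $0$, and for $\mathrm{Re}\,s>0$, the function $Z(f_s,B_{\xi,\phi'})$ is holomorphic in $s$, jointly continuous, and rapidly decreasing in $\phi'$. For $\mathrm{Re}\,s<\frac12$, the factor $\gamma(s+\frac12,\phi'\otimes\phi)$ is holomorphic and polynomially bounded in $\phi'$. So (8) continues to $0<\mathrm{Re}\,s<\frac12$.

Put $s=\frac12-z$. The representations $\phi'\otimes\phi$ and $\rho\phi$ are self-dual with trivial determinant. The ratio of $\gamma$-factors in (8) therefore equals $\gamma(2z,\rho\phi)/\gamma(z,\phi'\otimes\phi)$. The left side of (8) is holomorphic at $s=\frac12$ by Proposition 4. Letting $z\to0^+$ and using Proposition 7 gives (7).

In general, take $f$ flat in $\lambda$ as well. By Proposition 4, (Q3) and (Q4), both sides of (7) are holomorphic on the connected domain $e(\lambda)<\frac12$. They agree for imaginary $\lambda$, and hence everywhere. ∎

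We have $Z(f_{1/2},B_{\xi,\phi_\lambda})=\ell(\sigma_\lambda(\xi)z_f)$, and $\sigma_\lambda(\xi)z_f$ is a smooth vector. Write $R(\xi)$ for the right regular action. Applying (7) to the left translates of $\xi$ gives
$$R(\xi)A\big(M(\tfrac12)f_{1/2}\big)(g)=\kappa\,\epsilon(\sigma_\lambda)\,c(\tfrac12,\sigma_\lambda,\pi_\lambda)\;\ell\big(\sigma_\lambda(g)\sigma_\lambda(\xi)z_f\big).\tag{9}$$
Only the generic summand of $\sigma_\lambda$ contributes, so (9) applies to every local component of $\sigma$.

## 8. Proof of Theorem 1

Choose pure tensors $f,\Phi$ with $D=D(E_f)\ne0$, and take $S$ sufficiently large. Identify the vectors of $\sigma$ and $\bar\sigma$ that are unramified outside $S$ with $\sigma_S$ and $\sigma_S^\vee$, compatibly with the Petersson pairing. By uniqueness of Whittaker functionals there are constants $w,w^\vee$ with
$$\mathcal W(\varphi)(1)=w\,\ell_S(\varphi),\qquad\mathcal W^\vee(\varphi^\vee)(1)=w^\vee\ell^\vee_S(\varphi^\vee).$$
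By (Q4), we must show that $ww^\vee=\kappa2^{-k}\Delta^S/L^S(1,\sigma,\mathrm{Ad})$.

*The local constants cancel.* Clearly $\prod_{v\in S}\epsilon(\sigma_v)=1$. The functional equation $E(M(s)f_s)=E(f_s)$ and (Q1) give
$$\frac{L^S(2s,\pi,\rho)}{L^S(1-2s,\pi,\rho)}\,Z_S(M(s)f_s,W)=\frac{L^S(\frac12+s,\pi\times\pi)}{L^S(\frac12-s,\pi\times\pi)}\,Z_S(f_s,W).$$
By the global functional equations, these two ratios are $\prod_{v\in S}\gamma(2s,\rho\phi_v)$ and $\prod_{v\in S}\gamma(s+\frac12,\phi_v\otimes\phi_v)$. Comparing with (Q3), we get $\prod_{v\in S}c(s,\sigma_v,\pi_v)=1$.

*First computation of the descent.* Choose $\xi=\bigotimes_{v\in S}\xi_v$ with $R(\xi)D\ne0$, and put $x=\bigotimes_{v\in S}\sigma_v(\xi_v)z_{f_v}\in\sigma_S$.

For $v\notin S$, apply (9) to the unit of the spherical Hecke algebra. With Proposition 6, it shows that $\kappa^{-1}A(f'_v)$ is the normalized spherical Whittaker function $W_v^\circ$ of $\sigma_v$. Applying (9) also at the places in $S$, we obtain
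$$\mathcal W(R(\xi)D)(g)=\kappa\,m^S\,\ell_S(\sigma_S(g_S)x)\prod_{v\notin S}W_v^\circ(g_v).$$
This is the Whittaker function of the vector $\kappa m^Sw^{-1}x$ of $\sigma$. The unfolding identity in (Q1) shows that $D\in L^2_{\rm cusp,\psi}$, and $\mathcal W$ is injective on that space. Hence
$$R(\xi)D=\kappa\,m^Sw^{-1}x,\qquad x\ne0.\tag{10}$$

*Second computation.* Take the leading term of the unfolding identity at $s=\frac12$. The local integrals at $v\in S$ converge there, so
$$\langle R(\xi)D,\varphi^\vee\rangle=l^S\,w^\vee\langle x,\varphi^\vee\rangle,\qquad l^S=\lim_{s\to1/2}\frac{(s-\frac12)^kL^S(s+\frac12,\pi\times\pi)}{\Delta^S\,L^S(2,\pi,\rho)}.\tag{11}$$

Comparing (10) and (11) gives $ww^\vee=\kappa\,m^S/l^S$. Finally,
$$L^S(s,\pi\times\pi)=L^S(s,\pi,\rho)\,L^S(s,\sigma,\mathrm{Ad}),$$
and both $L^S(s,\pi\times\pi)$ and $L^S(s,\pi,\rho)$ have a pole of order exactly $k$ at $s=1$. Since $2s-1=2(s-\frac12)$,
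$$\frac{m^S}{l^S}=\frac{\Delta^S}{2^k\,L^S(1,\sigma,\mathrm{Ad})}.$$
This proves Theorem 1. ∎
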